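\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cS{\mathcal{S}}
\def\d{\partial}
\def\HF{\widehat{HF}}
\def\HFK{\widehat{HFK}}
\def\HFL{\widehat{HFL}}
\def\rk{\operatorname{rk}}
\def\codim{\operatorname{codim}}
\numberwithin{equation}{section}

\title{Satellite knots and the dimension of knot Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every non-trivial satellite operation at least doubles the quantity $\dim \HFK - 1$. This answers, with the optimal constant, the question of whether the knot Floer homology of a satellite is at least as large as that of its companion. We also show that $\dim \HFK$ bounds the number of JSJ pieces of a knot exterior.
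\end{abstract}

\maketitle

\section{Introduction}

The knot Floer homology $\HFK(K)$ of a knot $K \subset S^3$ is a vector space of odd dimension over $\F = \Z/2\Z$. Thus
\[ \rho(K) = \tfrac{1}{2} \big( \dim \HFK(K) - 1 \big) \]
is a non-negative integer, and it vanishes only for the unknot $U$ \cite{OSgenus}. A \emph{pattern} is a knot $P \subset D^2 \times S^1$. We write $w(P)$ for its winding number and $P(K)$ for the satellite with pattern $P$ and companion $K$. We call $P$ \emph{non-trivial} if it does not lie in a $3$-ball and is not isotopic to the core of the solid torus.

A satellite is expected to be more complicated than its companion. For L-space knots this is a theorem: if $P(K)$ is an L-space knot, then so is $K$. Hom \cite{Hom} derived this from a gluing criterion for L-spaces, which was then proved by Hanselman, Rasmussen, and Watson \cite{HRW}. For arbitrary knots, the corresponding question is whether
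\begin{equation}\label{eqn:question}
\dim \HFK(P(K)) \geq \dim \HFK(K)
\end{equation}
for every non-trivial pattern. When $w(P) = \pm 1$, the exterior of $P(K)$ has a degree one map to that of $K$, so \eqref{eqn:question} is then a case of the question of whether such maps give rank inequalities; c.f. \cite{JM}.

Shen \cite{Shen} proved \eqref{eqn:question} for $(1,1)$-patterns, a class which includes cables, the Whitehead pattern, and the Mazur pattern. Shen also proved that $\dim \HFK(P(K)) \geq \dim \HFK(P(U))$ for every pattern. For closed manifolds, lower bounds for $\HF$ of a union along a torus appear in \cite{HL, Eftekhary, HRW}. As far as we know, \eqref{eqn:question} has remained open for general patterns.

Our main result is a stronger inequality, valid for all patterns.

\begin{theorem}\label{thm:main}
Let $P$ be a non-trivial pattern. Then for every knot $K \subset S^3$,
\[ \rho(P(K)) \geq \max \{ 2, |w(P)| \} \cdot \rho(K). \]
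In particular, $\dim \HFK(P(K)) \geq 2 \dim \HFK(K) - 1$.
\end{theorem}

\begin{remark}
A twisted satellite is an untwisted satellite with a different pattern, so the theorem applies to every framing.
\end{remark}

\noindent The argument also applies to several companions at once, which gives the following.

\begin{theorem}\label{thm:JSJ}
The exterior of a non-trivial knot $K \subset S^3$ has at most $\rho(K)$ pieces in its JSJ decomposition.
\end{theorem}

\begin{example}\label{ex:trefoil}
The $(2,3)$-cable of the right-handed trefoil is an L-space knot \cite{Hedden} with Alexander polynomial $t^3 - t^2 + 1 - t^{-2} + t^{-3}$. It therefore has $\rho = 2$, while the trefoil has $\rho = 1$. Its exterior has two JSJ pieces. Hence equality holds in both theorems.
\end{example}

\begin{example}\label{ex:twist}
Let $K$ be the twist knot with Alexander polynomial $-nt + (2n+1) - nt^{-1}$, so that $\rho(K) = 2n$. By the cabling formula of \cite{HW}, the $(2,1)$-cable of $K$ has $\rho = 4n$. Thus the constant $2$ in Theorem \ref{thm:main} cannot be improved even for companions with large knot Floer homology.
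\end{example}

Our setup resembles that of \cite{Hom}. There, the pattern is replaced by a link $P \cup J$ with $J$ unknotted. The pattern side of the companion torus is examined one slope at a time, and a gluing theorem turns this information into a statement about $P(K)$. The meridian of $K$ is never a strict L-space slope of a non-trivial companion, so it has to be accounted for on the pattern side, where it is the limit of twisting along $J$. We work at this limiting slope, which is $0$-surgery on $J$, and prove an inequality between dimensions (Lemma \ref{lem:gluing}). The inequality comes from Zemke's surgery formula and a lemma in linear algebra. The contribution of the pattern is then estimated by sutured manifold decompositions.

The bound in Theorem \ref{thm:JSJ} is attained, but we do not know how close it is to the truth for large $\rho$.

\begin{question}
Is the number of JSJ pieces of the exterior of $K$ at most a constant multiple of $\log \dim \HFK(K)$?
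\end{question}

\section{Proof of Theorems}

We begin with the results that we quote. Let $L$ be a link in a closed, connected, oriented 3-manifold $Y$. Its components need not be null-homologous. We write $\HFL(Y, L)$ for the sutured Floer homology of the exterior of $L$, with two meridional sutures on each boundary torus. For a knot, this is $\HFK$.

Let $\cS = \F[[U, V]]$. By a \emph{complex} we mean a finitely generated free $\cS$-module $E$ with an $\cS$-linear differential; gradings play no role. For a component $J$ of $L$, let $E(L, J)$ be the link Floer complex of an admissible diagram with two basepoints on each component. The variables $U$ and $V$ record the basepoints on $J$, and the variables of all other components are set to zero. Thus the homology of $E(L, J)/(U, V)$ is $\HFL(Y, L)$.

\begin{theorem}[{\cite{Zemkegeneral}}]\label{thm:surgery}
Let $Y'$ be the result of surgery on $J$ along a slope at distance one from its meridian, and let $L' \subset Y'$ be the image of $L \setminus J$. Let $A = E(L, J)/UV$. There are a differential $\F[T, T^{-1}]$-module $B$ and $\F$-linear chain maps $v, h \colon A \to B$ with
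\[ v(Vx) = T v(x) \qquad \textup{and} \qquad h(Ux) = T^{-1} h(x), \]
such that the mapping cone of $v + h$ has homology $\HFL(Y', L') \otimes \F^2$ if $L'$ is non-empty, and $\HF(Y')$ if $L'$ is empty.
\end{theorem}

\begin{remark}
This is the hat version of Zemke's surgery formula for arbitrary links in closed 3-manifolds, in which only the component $J$ is surgered. It extends the formulas of \cite{OSinteger, MO}, and is used to compute knot Floer complexes of satellites in \cite{CZZ}. The factor $\F^2$ comes from the basepoint which $J$ leaves behind in $Y'$. We need this generality because our $J$ has infinite order in homology.
\end{remark}

For a knot $K \subset S^3$, write $C_K = E(K, K)$. The homology of $C_K/V$ has rank one over $\F[[U]]$, and the homology of $C_K/U$ has rank one over $\F[[V]]$.

\begin{proposition}[{\cite[Section 11]{OSlinks}; see also \cite{Zemkebordered}}]\label{prop:kunneth}
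If $L \# K$ is obtained by summing $K$ into the component $J$, then $E(L \# K, J \# K) \simeq C_K \otimes_\cS E(L, J)$.
\end{proposition}

We also use the following properties of sutured Floer homology. Let $x$ denote the Thurston norm.

\begin{theorem}[{\cite{Juhaszdecomp, Juhaszpolytope, FJR}}]\label{thm:sutured}
A taut balanced sutured manifold has non-zero $SFH$, and adding a pair of sutures parallel to a given suture tensors $SFH$ with $\F^2$.

Let $N$ be the exterior of a non-split link in $S^3$ with at least two components, and let $\gamma$ consist of two parallel essential sutures on each boundary torus. The group $SFH(N, \gamma)$ is graded by an affine space over $H_1(N)$. Let $S$ be a norm-minimizing surface without closed components, representing $\varphi \in H_2(N, \d N)$. Suppose that $\d S$ consists of essential curves in the interior of $R_+(\gamma)$, oriented coherently on each torus. Then:
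\begin{enumerate}
\item \label{it:width} the maximum and minimum of $\varphi$ on the support of $SFH(N, \gamma)$ differ by $x(\varphi)$;
\item \label{it:outer} if the manifold $(N', \gamma')$ obtained by decomposing along $S$ has non-zero $SFH$, then $SFH(N', \gamma')$ is isomorphic to the summand of $SFH(N, \gamma)$ on which $\varphi$ is minimal;
\item \label{it:euler} up to a unit, the graded Euler characteristic of $SFH(N, \gamma)$ is the multivariable Alexander polynomial of the link times $\prod_i (1 - [s_i])$, where $s_i$ is a suture on the $i$th torus.
\end{enumerate}
\end{theorem}

Next, we set up the algebra. For a complex $E$, let $t(E)$ be the dimension over $\F$ of the subspace of $H_*(E/UV)$ consisting of classes killed by a power of $U$ and by a power of $V$. This is an invariant of the homotopy type of $E$. Call $E$ \emph{reduced} if $\d E \subset (U, V) E$. Since $\cS$ is local, every complex is homotopy equivalent to a reduced one.

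Let $E$ be reduced, and let $\bar E = E/(U, V)$. By the Smith normal form over $\F[[U]]$, the quotient $E/V$ is a direct sum of \emph{isolated generators}, with zero differential, and \emph{pairs} $a, b$ with $\d a = U^\ell b$ and $\ell \geq 1$. Define subspaces
\[ T_U \subset Z_U \subset \bar E \]
as the images of the torsion submodule of $H_*(E/V)$ and of all of $H_*(E/V)$, respectively. Thus $T_U$ is spanned by the elements $b$, and $Z_U$ is spanned by these together with the isolated generators. Define $T_V \subset Z_V \subset \bar E$ in the same way, using $E/U$.

Write $\d$ as a matrix in some basis of $E$, and let $\Phi$ be the derivative of this matrix with respect to $U$. This is the basepoint action studied in \cite{Sarkar}. Let $\bar \Phi$ be the induced endomorphism of $\bar E$. It is the coefficient of $U$ in $\d$, and does not depend on the basis because $E$ is reduced. In the normal form above, $\bar \Phi(a) = b$ for each pair with $\ell = 1$, and $\bar \Phi$ kills all other generators. Hence
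\begin{equation}\label{eqn:phiU}
\bar \Phi(\bar E) \subset T_U, \qquad \bar \Phi(Z_U) = 0, \qquad \bar \Phi^2 = 0.
\end{equation}
Differentiating $\d^2 = 0$ gives $\Phi \d = \d \Phi$. So $\Phi$ induces an $\F[[V]]$-linear chain endomorphism of $E/U$, and therefore
\begin{equation}\label{eqn:phiV}
\bar \Phi(Z_V) \subset Z_V, \qquad \bar \Phi(T_V) \subset T_V.
\end{equation}
Let $\varepsilon(E)$ be the rank of the map induced by $\bar \Phi$ on $Z_V/T_V$.

\begin{lemma}\label{lem:torsion}
If $E$ is reduced, then $t(E) \geq \dim T_U - \varepsilon(E)$.
\end{lemma}

\begin{proof}
Let $f = \rk \bar \Phi$, let $c$ be the codimension of $Z_U + Z_V$ in $\bar E$, and let $m = \dim (T_U \cap T_V)$. We will show that
\begin{itemize}
\item $t(E) \geq c + m + \dim T_U - f$,
\item $f \leq c + m + \varepsilon(E)$.
\end{itemize}
Together, these give the lemma.

The short exact sequence
\[ 0 \to E/UV \to E/V \oplus E/U \to \bar E \to 0 \]
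induces an exact triangle of $\cS$-modules. The map $H_*(E/V) \oplus H_*(E/U) \to \bar E$ has image $Z_U + Z_V$. So the image $I \subset H_*(E/UV)$ of the connecting map has dimension $c$, and it is killed by $U$ and $V$.

Let $\Theta$ be the direct sum of the torsion submodules of $H_*(E/V)$ and $H_*(E/U)$. A pair with exponent $\ell$ contributes $\ell$ to $\dim \Theta$. Exactly $f$ of the $\dim T_U$ pairs in $E/V$ have $\ell = 1$, so
\[ \dim \Theta \geq (2 \dim T_U - f) + \dim T_V. \]
The map $\Theta \to \bar E$ has image $T_U + T_V$, of dimension $\dim T_U + \dim T_V - m$. Its kernel therefore has dimension at least $m + \dim T_U - f$. By exactness, each element of this kernel lifts to $H_*(E/UV)$. High powers of $U$ and of $V$ send such a lift into $I$, so still higher powers kill it. The lifts, together with $I$, give the first inequality.

For the second, $\bar \Phi$ kills $Z_U$ by \eqref{eqn:phiU}, so $f \leq c + \dim \bar \Phi(Z_V)$. The subspace
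\[ Z' = \{ z \in Z_V \mid \bar \Phi(z) \in T_V \} \]
has codimension $\varepsilon(E)$ in $Z_V$. Also $\bar \Phi(Z') \subset T_U \cap T_V$ by \eqref{eqn:phiU}. Hence $\dim \bar \Phi(Z_V) \leq \varepsilon(E) + m$, as required.
\end{proof}

\begin{lemma}\label{lem:tensor}
Let $K \subset S^3$ be a knot and $D$ a reduced complex. Then
\[ t(C_K \otimes_\cS D) \geq \rho(K) \cdot \rk D. \]
\end{lemma}

\begin{proof}
Let $C$ be a reduced model for $C_K$, which has rank $2\rho(K) + 1$. Then $E = C \otimes_\cS D$ is reduced. Let $n$ be the number of isolated generators of $D/V$. The complex $C/V$ has one isolated generator, and the tensor product of a pair with anything has torsion homology. So $E/V$ has $n$ isolated generators, and
\begin{equation}\label{eqn:TU}
\dim T_U(E) = \frac{(2\rho(K) + 1) \rk D - n}{2} = \rho(K) \cdot \rk D + \dim T_U(D).
\end{equation}

The same reasoning, applied to $E/U$, shows that the tensor product of cycles induces an isomorphism
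\[ \frac{Z_V(C)}{T_V(C)} \otimes \frac{Z_V(D)}{T_V(D)} \cong \frac{Z_V(E)}{T_V(E)}. \]
By the Leibniz rule, $\bar \Phi_E = \bar \Phi_C \otimes 1 + 1 \otimes \bar \Phi_D$. The first factor above is one-dimensional and $\bar \Phi_C^2 = 0$, so $\bar \Phi_C$ acts on it by zero. Therefore
\[ \varepsilon(E) = \varepsilon(D) \leq \rk \bar \Phi_D \leq \dim T_U(D), \]
where the last inequality uses \eqref{eqn:phiU}. Now combine this with \eqref{eqn:TU} and Lemma \ref{lem:torsion}.
\end{proof}

We can now prove the gluing inequality. Let $M_K$ denote the exterior of $K$.

\begin{lemma}\label{lem:gluing}
Let $L \subset Y$ be a link with at least two components, and let $J$ be one of them. Form $Y'$ by removing a neighborhood of $J$ and gluing in $M_K$, by any orientation-reversing homeomorphism which matches the meridional slopes of $J$ and $K$. Let $L' \subset Y'$ be the image of $L \setminus J$. Then
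\[ \dim \HFL(Y', L') \geq \frac{\rho(K)}{2} \cdot \dim \HFL(Y, L). \]
\end{lemma}

\begin{proof}
The exterior of $J \# K$ is the union of the exteriors of $J$ and $K$ along a meridional annulus. Filling it along a slope at distance one from the meridian identifies the two remaining meridional annuli. As we vary the slope and the orientation of $K$, we obtain every gluing which matches the meridional slopes. Thus $(Y', L')$ is obtained from $(Y, L \# K)$ by a surgery on $J \# K$ to which Theorem \ref{thm:surgery} applies.

Let $D$ be a reduced model for $E(L, J)$, so that $\rk D = \dim \HFL(Y, L)$. Let $A$, $v$, and $h$ be as in Theorem \ref{thm:surgery} for $J \# K$. Suppose that $\xi \in H_*(A)$ satisfies $U^j \xi = V^j \xi = 0$ for some $j$. Then $T^j v_*(\xi) = 0$ and $T^{-j} h_*(\xi) = 0$. Since $T$ is invertible, $\xi$ lies in the kernel of $(v + h)_*$. The homology of a mapping cone is at least as large as this kernel. By Proposition \ref{prop:kunneth} and Lemma \ref{lem:tensor},
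\[ 2 \dim \HFL(Y', L') \geq t(C_K \otimes_\cS D) \geq \rho(K) \cdot \dim \HFL(Y, L). \qedhere \]
\end{proof}

We now turn to satellites. As in \cite{Hom}, we describe the pattern by a link. Let
\[ L = P \cup J_1 \cup \dots \cup J_k \subset S^3 \]
be a non-split link such that $J_1 \cup \dots \cup J_k$ is an unlink and $k \geq 1$. Let $N$ be the exterior of $L$. Given knots $K_1, \dots, K_k$, remove a neighborhood of each $J_i$ and glue in $M_{K_i}$, exchanging meridians and longitudes. The result is $S^3$, and we denote the image of $P$ by $L(K_1, \dots, K_k)$. For $k = 1$, this is $P(K_1)$.

Let $\gamma$ consist of two meridians of $P$ and two $0$-framed longitudes of each $J_i$, and set
\[ a(L) = \dim SFH(N, \gamma). \]
Perform $0$-surgery on every $J_i$. Then $P$ and the cores of the surgeries form a link in $\#^k (S^1 \times S^2)$ whose $\HFL$ is $SFH(N, \gamma)$. The satellite construction matches the meridian of $K_i$ with the meridian of the $i$th core. Applying Lemma \ref{lem:gluing} to the $k$ cores in turn, we obtain
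\begin{equation}\label{eqn:satellite}
\dim \HFK \big( L(K_1, \dots, K_k) \big) \geq \frac{a(L)}{2^k} \prod_{i=1}^k \rho(K_i).
\end{equation}

It remains to bound $a(L)$ from below. Choose disjoint disks $D_i$ bounded by the $J_i$ and transverse to $P$. Let $W \subset H_2(N, \d N; \R)$ be the $k$-dimensional subspace spanned by the classes $\varphi_i = [D_i \cap N]$.

\begin{lemma}\label{lem:pattern}
If $x(\varphi) > 0$ for every non-zero $\varphi \in W$, then $a(L) \geq (k+1) 2^{k+1}$.
\end{lemma}

\begin{proof}
Let $\varphi = \sum c_i \varphi_i$ be a non-zero integral class. Its boundary consists of $c_i$ longitudes of each $J_i$ and some number of meridians of $P$. Choose an incompressible norm-minimizing representative $S$ whose boundary is coherently oriented on each torus. Closed surfaces are trivial in $H_2(N, \d N)$, so we may discard closed components. The curves of $\d S$ are parallel to the sutures, and we isotope them into $R_+(\gamma)$. Thus Theorem \ref{thm:sutured} applies to $S$.

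Evaluating the classes in $W$ maps the support of $SFH(N, \gamma)$ to a finite subset of $W^*$, well defined up to translation. Let $\Pi$ be its convex hull. By Theorem \ref{thm:sutured}\eqref{it:width}, the lattice polytope $\Pi$ has positive width in every non-zero integral direction. So it is $k$-dimensional and has at least $k + 1$ vertices. It suffices to show that the summand of $SFH(N, \gamma)$ lying over each vertex has dimension at least $2^{k+1}$.

A given vertex is the unique minimum on $\Pi$ of every class in some open cone in $W$. Choose an integral class $\varphi$ in this cone with every $c_i \neq 0$, and let $S$ be as above. Let $N'$ be $N$ cut along $S$. Let $\gamma_0$ consist of one suture in each annulus of $\d N \setminus \d S$, together with the two meridians of $P$ if $\d S$ misses the torus around $P$. Since $N$ is irreducible and $S$ is incompressible and norm-minimizing, $(N', \gamma_0)$ is taut \cite{Gabai}. It is also balanced, so $SFH(N', \gamma_0) \neq 0$.

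Now decompose $(N, \gamma)$ along $S$, obtaining $(N', \gamma')$. On a torus which meets $S$, the annulus of $\d N \setminus \d S$ containing $R_-(\gamma)$ carries three sutures of $\gamma'$, and each of the other annuli carries one. Thus $\gamma'$ is obtained from $\gamma_0$ by adding one pair of parallel sutures for each torus which meets $S$. If all $k + 1$ tori meet $S$, then $\dim SFH(N', \gamma') \geq 2^{k+1}$.

Otherwise, $S$ meets the $k$ tori around the $J_i$ and misses the torus around $P$. The component of $N'$ containing the latter torus then contains at least two components of $R_-(\gamma_0)$. So $H_1(N', R_-(\gamma_0))$ is infinite, and the Euler characteristic of $SFH(N', \gamma_0)$ is zero \cite{FJR}. Hence $\dim SFH(N', \gamma_0) \geq 2$, and again $\dim SFH(N', \gamma') \geq 2^{k+1}$.

By Theorem \ref{thm:sutured}\eqref{it:outer}, $SFH(N', \gamma')$ is the summand over the chosen vertex. This completes the proof.
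\end{proof}

Under the hypothesis of Lemma \ref{lem:pattern}, the right side of \eqref{eqn:satellite} is at least the even integer $2(k+1) \prod \rho(K_i)$. The left side is odd, so
\begin{equation}\label{eqn:multi}
\rho \big( L(K_1, \dots, K_k) \big) \geq (k+1) \prod_{i=1}^k \rho(K_i).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L = P \cup J$ be the link associated to the pattern, and let $w = w(P)$. The link is non-split because $P$ does not lie in a ball. Let $\varphi$ be the class of the punctured disk bounded by $J$.

We first show that $\rho(P(K)) \geq 2 \rho(K)$. If $x(\varphi) > 0$, this is \eqref{eqn:multi} with $k = 1$. Suppose that $x(\varphi) = 0$. Choose a norm-minimizing surface whose boundary is one longitude of $J$ and $|w|$ meridians of $P$. The component containing the longitude is a disk or an annulus. It cannot be a disk, since $L$ is non-split. So it is an annulus, and some meridional disk of the solid torus meets $P$ exactly once. Then $P$ is the core summed with a knot $K'$, which is non-trivial because $P$ is not the core. In this case $P(K) = K \# K'$, and
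\[ \dim \HFK(P(K)) = \dim \HFK(K) \cdot \dim \HFK(K') \geq 3 \dim \HFK(K). \]
This gives $\rho(P(K)) \geq 2\rho(K)$ as well.

Next, we show that $\rho(P(K)) \geq |w| \rho(K)$. We may assume that $w \neq 0$. Let $u$ and $s$ be the classes of the meridians of $P$ and $J$. The longitude of $J$ has class $u^{w}$. By Theorem \ref{thm:sutured}\eqref{it:euler}, the graded Euler characteristic of $SFH(N, \gamma)$ is
\[ (1 - u)(1 - u^w) \Delta_L(u, s) = \sum_i (1 - u)(1 - u^w) f_i(u) \, s^i \]
for some integral Laurent polynomials $f_i$. Since $J$ is unknotted, the Torres formula shows that $\Delta_L(1, s)$ equals $1 + s + \dots + s^{|w| - 1}$ up to a unit. So at least $|w|$ of the $f_i$ are non-zero.

For each such $i$, the coefficient of $s^i$ is a non-zero Laurent polynomial in $u$ with a multiple root at $u = 1$. The sum of the absolute values of its coefficients is even, because it vanishes at $1$. This sum is not $2$, because $u^p - u^q$ has a simple root at $1$. So the sum is at least $4$, and $a(L) \geq 4|w|$. Now \eqref{eqn:satellite} gives $\dim \HFK(P(K)) \geq 2|w| \rho(K)$. The left side is odd, so $\rho(P(K)) \geq |w| \rho(K)$.
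\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:JSJ}]
Let $j(K)$ be the number of JSJ pieces of $M_K$. We induct on $j(K)$. If $j(K) = 1$, the claim holds because $K$ is non-trivial.

Suppose that $j(K) > 1$. By the structure theorem for knot exteriors (see \cite{Budney}), we have $K = L(K_1, \dots, K_k)$, where the exterior $N$ of $L$ is the JSJ piece adjacent to $K$, the $K_i$ are non-trivial, and $j(K) = 1 + \sum j(K_i)$. Moreover, one of the following holds:
\begin{enumerate}
\item \label{it:sum} $k \geq 2$ and $K = K_1 \# \cdots \# K_k$,
\item \label{it:cable} $k = 1$ and $K$ is a cable of $K_1$,
\item \label{it:hyp} $N$ is hyperbolic.
\end{enumerate}
By induction, it is enough to show that $\rho(K) \geq 1 + \sum \rho(K_i)$. Note that $\rho(K_i) \geq 1$ for each $i$.

In case \eqref{it:sum},
\[ 2\rho(K) + 1 = \prod_i \big( 2\rho(K_i) + 1 \big) \geq 1 + 2 \sum_i \rho(K_i) + 4. \]
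In case \eqref{it:cable}, Theorem \ref{thm:main} gives $\rho(K) \geq 2\rho(K_1) \geq 1 + \rho(K_1)$. In case \eqref{it:hyp}, the Thurston norm of $N$ is non-degenerate, so \eqref{eqn:multi} applies. The product in \eqref{eqn:multi} is at least $1$ and at least each $\rho(K_i)$. Hence $\rho(K) \geq 1 + \sum \rho(K_i)$, as desired.
\end{proof}

\section{Further Remarks}

The proof of Lemma \ref{lem:gluing} also applies when $L'$ is empty, and the factor $\F^2$ is then absent. Let $M$ be a compact, connected, oriented 3-manifold with torus boundary, glued to $M_K$ in any way. Let $\mu \subset \d M$ be the slope matched with the meridian of $K$, and let $c_\mu$ be the core of the Dehn filling $M(\mu)$. We obtain
\[ \dim \HF(M \cup M_K) \geq \rho(K) \cdot \dim \HFK(M(\mu), c_\mu). \]
The L-space gluing criterion of \cite{HRRW, HRW} decides whether the left side is as small as homology allows, and it involves every slope. The inequality above uses only the slope $\mu$, and it holds whether or not the union is an L-space.

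Theorem \ref{thm:main} restricts the satellites with small knot Floer homology. For instance, suppose that $P$ and $K$ are non-trivial and $\dim \HFK(P(K)) \leq 7$. Then $\rho(K) = 1$, so $K$ is a trefoil by \cite{HeddenWatson}, and $|w(P)| \leq 3$.

Finally, the two theorems limit the satellite structure of every knot which is ribbon concordant to a given one.

\begin{proposition}
Suppose that there is a ribbon concordance from a non-trivial knot $K_0$ to $K_1$. Then the exterior of $K_0$ has at most $\rho(K_1)$ JSJ pieces. Moreover, if $K_0 = P_1(P_2(\cdots P_d(K) \cdots))$ with $K$ and the $P_i$ non-trivial, then
\[ \prod_{i=1}^d \max \{ 2, |w(P_i)| \} \leq \rho(K_1). \]
In particular, $d \leq \log_2 \rho(K_1)$.
\end{proposition}

\begin{proof}
By \cite{Zemkeribbon}, a ribbon concordance from $K_0$ to $K_1$ induces an injection of $\HFK(K_0)$ into $\HFK(K_1)$. So $\rho(K_0) \leq \rho(K_1)$. The first claim now follows from Theorem \ref{thm:JSJ}. The second follows by applying Theorem \ref{thm:main} $d$ times, since $\rho(K) \geq 1$.
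\end{proof}

\end{document}
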